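# The −7/2 law for multidimensional potential Burgers turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper deals with the stationary solution of the inviscid stochastic Burgers equation
$$\partial_t u+(u\cdot\nabla)u=\nabla\partial_tW,\qquad u=\nabla\psi,\qquad x\in\mathbb T^d=(\mathbb R/\mathbb Z)^d,\quad d\ge2 .$$
The force is Gaussian, white in time, statistically homogeneous and carried by finitely many Fourier modes.

Outside the shocks we study the largest compression rate, the negative of the divergence, and the density of transported matter. We prove that each of them has a probability density equivalent to $C\lambda^{-7/2}$ as $\lambda\to\infty$, with $0<C<\infty$. We also show that large gradients are asymptotically of rank one, and that the regular part of $\nabla u$ has a moment of order $p>0$ exactly when $p<5/2$.

The exponent does not depend on the dimension. This establishes, in the forced stationary regime, the universality predicted by Frisch, Bec and Villone. The main tool is a fourth-order version of the one-sided estimate of Kruzhkov type used in [Bor].

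## Abbreviations

- 1d, multi-d: one-dimensional, multidimensional
- a.e., a.s.: almost every, almost surely
- (CM): the Cameron–Martin properties listed in Section 2.2

## 1. Introduction

### 1.1. Large gradients in Burgers turbulence

Let $u=\nabla\psi$ be the stationary entropy solution of
$$\partial_t u+(u\cdot\nabla)u=\nabla\partial_tW . \tag{1.1}$$
At a fixed time, $\nabla u$ is a matrix-valued measure. Its singular part contains the shocks, which govern the structure functions and the energy spectrum. Its regular part $\Xi$ is the gradient seen at a typical point. We ask how often $\Xi$ is large.

Strong expansion is very unlikely. Strong compression occurs just before a shock is born and, in multi-d, also along the edges of shock surfaces. The following heuristic count suggests its frequency. Near such a point, the action of a trajectory, deformed by an amount $\sigma$ in its softest direction, changes by about
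$$\tfrac12\varepsilon\sigma^2+\eta\sigma^3+\mu\sigma^4 .$$
The gradient is of order $1/\varepsilon$, and volumes have been compressed by a factor $\varepsilon$. The trajectory has avoided the shocks only if this polynomial is nonnegative, that is, if $\eta^2\le2\varepsilon\mu$. The gradient should therefore exceed $\lambda$ with probability of order
$$\int_0^{1/\lambda}\varepsilon\sqrt\varepsilon\,d\varepsilon\sim\lambda^{-5/2},$$
which corresponds to a density $\lambda^{-7/2}$.

The weak point of this count is $\mu$. In the stationary regime it depends on the whole history of the force. It is not clear that it exists, or that $\sqrt\mu$ is integrable. If integrability failed, nascent singularities could cluster and change the exponent.

### 1.2. State of the art and setting

In 1d, the exponent $7/2$ was proposed by E, Khanin, Mazel and Sinai [EKMS], against the values $5/2$ [Pol] and $3$ [GK]. E and Vanden-Eijnden [EV] derived it from a master equation, under working assumptions on the shocks. Bec [Bec] confirmed it numerically and gave a formal Lagrangian expression for the constant. He also pointed out that the absence of clustering remained to be proved.

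In multi-d, Frisch, Bec and Villone [FBV] predicted that the exponent is $7/2$ in every dimension. Their argument uses normal forms, and concerns the mass density in the unforced equation with smooth random data. The responsible singularities, which they call kurtoparabolic points, persist in time, unlike the isolated preshocks of 1d. See [BK] for a survey.

The rigorous multi-d theory is less detailed. Iturriaga and Khanin [IK] constructed the stationary solution. For kicked forces, Khanin and Zhang [KZ] proved hyperbolicity of the global minimiser and smoothness near it, and exponential convergence is proved in [IKZ]. Boritchev [Bor] obtained sharp estimates for Sobolev norms, structure functions and the spectrum, but did not consider the distribution of the gradient. His bound on $\nabla u$ in $L_1$ gives a tail of order at most $\lambda^{-1}$. We know of no rigorous determination of the tail for $d\ge2$.

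Our starting point is the key idea of [Bor], a stochastic form of Kruzhkov's estimate [Kru]. The second derivatives of $\psi$ are bounded *from above* in terms of the recent force alone, and this one-sided bound replaces the missing regularity. We apply it in both directions of time along a minimiser, and we raise it from order two to order four. The fourth-order bound is again one-sided, which is all that the count above requires. As in [Bor, Section 5], we use a few components of the noise separately and freeze the others.

Several other ingredients are borrowed:

- The Lagrangian formula for the distribution and the quartic normal form appear formally in [Bec, FBV].
- The shear invariance of the noise is used, for instance, in [BCK].
- Corollary 4.2 is Mather's graph property [Mat].
- Deducing hyperbolicity from the transversality of two Riccati solutions goes back to the theory of Green bundles [Arn], and is the approach of [KZ].

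We treat only the quadratic Hamiltonian and zero viscosity. We make no claim about the limit of the gradient distributions of viscous solutions.

### 1.3. Plan of the paper

Section 2 fixes the setting and Section 3 states the results. Section 4 contains the second-order estimates and the passage to Lagrangian coordinates. In Section 5 we show that minimisers are rarely close to being degenerate. From this we deduce the fourth-order estimate in Section 6. Section 7 turns the count of Section 1.1 into a proof. One lemma, needed only for the mass density, is proved in the Appendix.

## 2. Notation and setup

### 2.1. Functions and paths

Functions on $\mathbb T^d$ are viewed as periodic functions, and curves are lifted to $\mathbb R^d$. We write $|\cdot|$ for the Euclidean norm of a vector or a matrix, and $A[z]=z\cdot Az$.

For a path $h\in H^1(I;\mathbb R^d)$, we put $\|h\|_I=\sup_I|h|+\int_I|\dot h|$ and denote its $L_2$ norm by $\|h\|_2$. If $f(r,z)$ is continuous in $r$ and smooth in $z$, we define
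$$\int_s^tf(dr,h_r)=f(t,h_t)-f(s,h_s)-\int_s^t\nabla f(r,h_r)\cdot\dot h_r\,dr .$$
Integrals with an additional $C^1$ factor are defined by the same integration by parts. All these integrals are pathwise.

We will use the functions
$$\chi(z)=\frac1{4\pi^2}\sum_{i=1}^d(1-\cos2\pi z_i),\qquad \mathbf s(z)=\Big(\frac{\sin2\pi z_i}{2\pi}\Big)_{1\le i\le d}.$$
Note that $\chi(z)=\frac12|z|^2+O(|z|^4)$, and that $\chi(z)$ is comparable to $\operatorname{dist}(z,\mathbb Z^d)^2$.

### 2.2. Random setting

Let $\mathcal N\subset\mathbb Z^d\setminus\{0\}$ be finite, with $\mathcal N\cap(-\mathcal N)=\emptyset$. We assume that $\mathcal N\cup(-\mathcal N)$ contains every $n$ with $1\le\sum|n_i|\le3$. The potential of the force is
$$W(t,x)=\sum_{n\in\mathcal N}\sigma_n\big(w_n(t)\cos2\pi n\cdot x+\tilde w_n(t)\sin2\pi n\cdot x\big),\qquad\sigma_n>0, \tag{2.1}$$
where the $w_n,\tilde w_n$ are independent two-sided Wiener processes on $(\Omega,\mathcal F,\mathbf P)$. The increments before time $t$ generate $\mathcal F_t$.

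Thus $W$ is a standard Wiener process in a finite-dimensional Euclidean space $(\mathcal V,\|\cdot\|)$ of trigonometric polynomials, taken modulo constants. Translations are isometries of $\mathcal V$. The even and odd parts of $W$ in $x$ are independent. The space $\mathcal V$ contains $\chi$, $\chi^2$, $(e\cdot\mathbf s)^2$ and $(e\cdot\mathbf s)^3$ for every $e\in\mathbb R^d$.

We refer to the following two standard facts as (CM). Let $\zeta\in L_2([0,1];\mathcal V)$ be deterministic and of norm 1.

- On $[0,1]$ we have $W=W^\circ+g\int_0^\cdot\zeta$, where $g$ is standard normal and independent of $W^\circ$.
- Adding a multiple of $\int_0^\cdot\zeta$ to $W$ replaces its law by an equivalent one.

### 2.3. Preliminaries

The action of a curve is
$$\operatorname{Act}_{s,t}(\gamma)=\int_s^t\tfrac12|\dot\gamma|^2dr+\int_s^tW(dr,\gamma_r).$$
The forced modes embed $\mathbb T^d$ in a Euclidean space, so the following result of [IK] applies. A.s. there is a continuous function $\psi$ on $\mathbb R\times\mathbb T^d$, unique up to a constant, such that
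$$\psi(t,x)=\min_{\gamma_t=x}\big(\psi(s,\gamma_s)+\operatorname{Act}_{s,t}(\gamma)\big),\qquad s<t. \tag{2.2}$$
The field $u(t)=\nabla\psi(t)$ is $\mathcal F_t$-measurable and stationary. It is the stationary solution of (1.1).

A *minimiser up to time $t$* is a curve on $(-\infty,t]$ which realises (2.2) for every $s<t$. Every $(t,x)$ is the endpoint of one. Minimisers are *characteristics*, that is, solutions of $d\dot\gamma=\nabla W(dr,\gamma)$. In the variables $(\gamma,\dot\gamma-\nabla W(r,\gamma))$ this is an ordinary differential equation with a global smooth flow.

Given a characteristic $\gamma$, the force in the moving frame is
$$W^\gamma(r,z)=\int^rW(d\rho,\gamma_\rho+z),\qquad M(r)=\nabla^2W^\gamma(r,0).$$
Let $V_j(r,z)$ be $W^\gamma(r,z)$ minus its Taylor polynomial of degree $j-1$ at $z=0$. If $|I|\le1$ and the increments of $W^\gamma$ on $I$ have norm at most $N$, then for every path $h$,
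$$\Big|\int_IV_j(dr,h_r)\Big|\le C_jN\,(\sup_I|h|)^{j-1}\,\|h\|_I . \tag{2.3}$$

We put
$$\mathcal E_{s,t}(h)=\int_s^t\tfrac12|\dot h|^2dr+\int_s^tV_2(dr,h_r),\qquad \varphi_r(z)=\psi(r,\gamma_r+z)-\psi(r,\gamma_r)-\dot\gamma_r\cdot z .$$
An integration by parts gives
$$\operatorname{Act}_{s,t}(\gamma+h)-\operatorname{Act}_{s,t}(\gamma)=[\dot\gamma\cdot h]_s^t+\mathcal E_{s,t}(h).$$
Hence, if $\gamma$ is a minimiser up to time $t$,
$$\varphi_t(h_t)\le\varphi_s(h_s)+\mathcal E_{s,t}(h), \tag{2.4}$$
with equality when $\gamma+h$ is also a minimiser.

A *Jacobi field* is a solution of $d\dot h=dM\,h$. If $J$ is an invertible matrix Jacobi field and $\Xi=\dot JJ^{-1}$ is symmetric, then $\Xi$ solves the Riccati equation $d\Xi=-\Xi^2dr+dM$. For every path $h$ we then have
$$\int_s^t\big(|\dot h|^2dr+dM[h]\big)=\big[\Xi[h]\big]_s^t+\int_s^t|\dot h-\Xi h|^2dr . \tag{2.5}$$

**Lemma 2.1.** *Suppose that the increments of $M$ on a unit interval are at most $N$, where $N\ge1$. Then every Jacobi field satisfies, on this interval,*
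$$\sup(|h|+|\dot h|)\le e^{CN}\inf(|h|+|\dot h|),\qquad \sup(|h|+|\dot h|)\le e^{CN}\|h\|_2 .$$

*Proof.* Normalise $M$ to vanish at the left endpoint and put $k=\dot h-Mh$. Then $\dot h=k+Mh$ and $\dot k=-Mk-M^2h$. So $m=N|h|+|k|$ has logarithmic derivative at most $CN$ in absolute value, which gives the first bound.

On an interval of length $c/N$ with $c$ small, $k$ varies by $O(cm)$. The equation for $h$ then forces $|h|\ge c'm/N$ at some point of this interval. Since $|\dot h|\le Cm$, the second bound follows. ∎

### 2.4. Agreements

Constants $C,c>0$ may change from line to line. They depend only on $d$, on the law of $W$, and on the exponents chosen in the statement at hand. We write $\mathbb P=\mathbf P\otimes dx$ on $\Omega\times\mathbb T^d$. By homogeneity, $\mathbb P$ describes the one-point statistics of the solution.

By Lemma 4.1 below, $\psi(t)$ is semiconcave. By Alexandrov's theorem, a.e. point is therefore *regular*: there $\psi(t)$ has a second-order expansion, and its supergradients have the corresponding first-order expansion. The Hessian at regular points is the regular part of $\nabla u$.

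## 3. Main results

Let $\Xi=\nabla^2\psi(1,x)$, and let $-\Lambda$ be its smallest eigenvalue. We write $\operatorname{div}u$ for $\operatorname{tr}\Xi$.

Next, spread matter with density 1 at time 0, and let each particle follow its characteristic. A particle *survives* if this characteristic is a minimiser up to time 1; otherwise it has been absorbed by a shock. Let $\rho(x)$ be the density of the surviving matter at time 1. The choice of time 1 is no restriction, since rescaling time only changes the $\sigma_n$.

**Theorem 3.1.** *Let $d\ge2$, and let $X$ be one of $\Lambda$, $-\operatorname{div}u$, $\rho$. Under $\mathbb P$, the variable $X$ has a density $q_X$ such that*
$$\lim_{\lambda\to+\infty}\lambda^{7/2}q_X(\lambda)=C_X\in(0,\infty).$$
*Moreover, $C_\Lambda=C_{-\operatorname{div}u}$.*

The constants are given by formula (7.8).

**Theorem 3.2.** *Conditionally on $\Lambda>\lambda$, the matrix $\Xi/\Lambda$ converges in law to $-e\otimes e$ as $\lambda\to\infty$, where $e$ is a random unit vector. Furthermore,*
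$$\lim_{\lambda\to\infty}\lambda^{5/2}\,\mathbb P(|\Xi|>\lambda)=\tfrac25C_\Lambda .$$
*In particular, for $p>0$, the moment $\mathbf E\int|\Xi|^pdx$ is finite if and only if $p<5/2$.*

Both theorems rest on the fourth-order estimate below. At a regular point $x$ of $\psi(0)$, put
$$\varphi(z)=\psi(0,x+z)-\psi(0,x)-\nabla\psi(0,x)\cdot z .$$
Let $K(x)<\infty$ be the least $K\ge1$ such that $\varphi(z)\ge-K|z|^2/2$ for all $z$. Let $S$ be the least number $S\ge1$ such that $\psi(0,x)-S|x|^2/2$ is concave.

**Theorem 3.3.** *For $\mathbb P$-a.e. $(\omega,x)$ there are homogeneous polynomials $P_j$ of degree $j$ such that*
$$\varphi(z)=P_2(z)+P_3(z)+P_4(z)+O(|z|^5).$$
*Let $b(x)$ be the least $b\ge0$ such that $\varphi(z)\le P_2(z)+P_3(z)+b|z|^4$ for all $z\in\mathbb R^d$. Then for every $m_0$ there is an $m$ such that*
$$\mathbf E\int_{\mathbb T^d}S^{m_0}K(x)^{-m}\,(1+b(x))^{1/2}dx<\infty . \tag{3.1}$$

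## 4. One-sided estimates of order two

Let $N_r$ be 1 plus the largest norm of an increment of $W$ on $[r-2,r+1]$. It has Gaussian tails, uniformly in $r$. The first lemma is the inviscid form of the estimate of [Bor, Section 4], together with its time-reversed counterpart. It holds for every continuous path $W$.

**Lemma 4.1.** *Let $\gamma$ be a minimiser up to a time $t\ge r$. On $[r-2,\min(t,r+1)]$, the velocity $\dot\gamma$ and the increments of $W^\gamma$ are at most $CN_r^2$. For $\rho\in[r-1,r]$ and all $z$,*
$$\varphi_\rho(z)\le CN_r^2|z|^2 .$$
*If $t\ge r+\tau$ with $0<\tau\le1$, then also*
$$\varphi_\rho(z)\ge-C(N_r^2+\tau^{-1})|z|^2 .$$

*Proof.* On a unit interval, compare $\gamma$ with a shortest segment which has the same endpoints on the torus. This gives
$$\tfrac12\|\dot\gamma\|_2^2-CN_r(1+\|\dot\gamma\|_2)\le CN_r,$$
so $\|\dot\gamma\|_2\le CN_r$. Hence the increments of $W^\gamma$ are at most $CN_r^2$. So are those of $\dot\gamma$, since $d\dot\gamma=\nabla W^\gamma(dr,0)$.

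Now use (2.3) and (2.4). For the upper bound, take $h$ affine from $0$ to $z$ on $[\rho-1,\rho]$. For the lower bound, take $h$ affine from $z$ to $0$ on $[\rho,\rho+\tau]$. ∎

**Corollary 4.2.** *If $\gamma,\gamma'$ are minimisers up to time $r+\tau$, then for $\rho\in[r-1,r]$,*
$$|\dot\gamma_\rho-\dot\gamma'_\rho|\le C(N_r^2+\tau^{-1})\operatorname{dist}(\gamma_\rho,\gamma'_\rho).$$

*Proof.* By Lemma 4.1, $\psi(\rho)$ has two-sided quadratic approximations at both points, with gradients $\dot\gamma_\rho$ and $\dot\gamma'_\rho$. Compare them at $\gamma_\rho$, and at the point obtained by moving from $\gamma_\rho$ a distance $\operatorname{dist}(\gamma_\rho,\gamma'_\rho)$ in the direction $\dot\gamma_\rho-\dot\gamma'_\rho$. ∎

We now introduce Lagrangian coordinates. Fix $s<t$ and a regular point $y$ of $\psi(s)$, with Hessian $A$. Let $\gamma^y$ be the characteristic with data $(y,\nabla\psi(s,y))$ at time $s$. Let $J=J^y$ be the matrix Jacobi field with $J(s)=I$ and $\dot J(s)=A$.

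On the space $H=\{h\in H^1([s,t];\mathbb R^d):h_t=0\}$, define
$$\mathcal A(h)=\varphi_s(h_s)+\mathcal E_{s,t}(h),\qquad Q(h)=A[h_s]+\int_s^t\big(|\dot h|^2dr+dM[h]\big). \tag{4.1}$$
The point $y$ survives up to time $t$ if and only if $\mathcal A\ge0$ on $H$. Since $\mathcal A(\sigma h)=\frac12\sigma^2Q(h)+o(\sigma^2)$, survival implies $Q\ge0$. By Jacobi's criterion, $Q$ is positive definite if and only if $J$ is invertible on $[s,t]$. If $Q\ge0$ is degenerate, then $\det J(t)=0$.

**Lemma 4.3.** *For a.e. $x$, exactly one minimiser ends at $(t,x)$. On $[s,t]$ it equals $\gamma^y$ for a regular $y$ at which $Q$ is positive definite, and $\nabla^2\psi(t,x)=\dot J(t)J(t)^{-1}$. For every measurable $f\ge0$,*
$$\int_{\mathbb T^d}f(x)\,dx=\int_{\mathbb T^d}1_{\{\mathcal A\ge0\}}\,f(\gamma^y_t)\det J^y(t)\,dy . \tag{4.2}$$

*Proof.* Let $\Sigma$ be the compact set of positions at time $s$ of minimisers up to time $t$. By Corollary 4.2, the map $T:\gamma_s\mapsto\gamma_t$ is well defined and Lipschitz from $\Sigma$ onto $\mathbb T^d$.

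If $\psi(t)$ is differentiable at $x$, Lemma 4.1 gives $\dot\gamma_t=\nabla\psi(t,x)$. So such an $x$ has a single minimiser. At a regular $y\in\Sigma$, the differential of $T$ relative to $\Sigma$ is $J^y(t)$. The area formula gives (4.2). It also shows that we may discard the $y$ which are irregular, are not density points of $\Sigma$, or have $\det J^y(t)=0$.

For the remaining $y$, with $x=T(y)$ regular, differentiate the supergradient $\dot\gamma^y_t$ with respect to $y$. This gives $\nabla^2\psi(t,x)J(t)=\dot J(t)$. ∎

In particular, $\rho(\gamma_1^y)=1/\det J^y(1)$ when $s=0$ and $t=1$.

**Lemma 4.4.** *Fix $y$ and condition on $\mathcal F_s$, with $y$ regular. After time $s$, the increments of $W^{\gamma^y}$ form a standard Wiener process in $\mathcal V$. The curve $\gamma^y$ depends only on its odd part, and $M$ only on its even part.*

*Proof.* The curve $\gamma^y$ is adapted and $C^1$. So $dW^{\gamma^y}$ is the image of $dW$ under an adapted isometry of $\mathcal V$, and Lévy's characterisation applies. The last sentence follows from $d\dot\gamma=\nabla W^\gamma(dr,0)$ and $M=\nabla^2W^\gamma(\cdot,0)$. ∎

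## 5. Lower estimates for the second variation

In this section and the next, we fix $K\ge1$ and put $\tau=1/(2K)$. We switch the force off after time 0, which does not affect $\psi$ at times $r\le0$.

Let $\gamma$ be the minimiser ending at $(\tau,\xi)$. We work under $\mathbb P_\tau=\mathbf P\otimes d\xi$, with expectation $\mathbb E_\tau$. Put $Z(r)=K+N_r^2$, so that $\mathbb E_\tau Z(r)^m\le C_mK^m$.

Two Riccati solutions are attached to $\gamma$:

- $\Xi(r)$ has terminal value $\nabla^2\psi(\tau,\xi)$. By Lemma 4.3, it is a.s. defined for all $r\le\tau$, and for each fixed $r$ it equals $\nabla^2\psi(r,\gamma_r)$ a.s.
- $\Theta(r)$, for $r<\tau$, is associated with the Jacobi fields which vanish at time $\tau$. It exists because the forms $Q$ are positive definite.

Put $B=\Xi-\Theta$, and let $\beta(r)$ be its smallest eigenvalue. For the form $Q$ on $[s,\tau]$ with $s<r$, formula (2.5) gives
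$$B(r)[z]=\min\{Q(h):h\in H,\ h_r=z\}>0 . \tag{5.1}$$
The test paths of Lemma 4.1, inserted in (2.5), show that for $r\le0$,
$$-CZ(r)\le\Theta<\Xi\le CZ(r)\qquad\text{on }[r-1,r]. \tag{5.2}$$

We also need a nonlinear margin. With $\mathcal A$ taken on $[r-1,\tau]$, let $\Delta(r)$ be the largest $\delta\ge0$ such that
$$\mathcal A(h)\ge\delta\int_{r-1}^r\chi(h)\qquad\text{for all }h\in H .$$

**Lemma 5.1.** *Let $1<p<2$. For all $r\le0$ and $0<\delta<1$,*
$$\mathbb P_\tau(\beta(r)<\delta)\le CK^C\delta^p,\qquad \mathbb P_\tau(\Delta(r)<\delta)\le CK^C\delta^{1/2}.$$

*Proof.* We show that, for $L\ge1$,
$$\mathbb P_\tau(\beta(r)<\delta,\ Z(r)\le L)\le CL^C\delta^2,\qquad\mathbb P_\tau(\Delta(r)<\delta,\ Z(r)\le L)\le CL^C\delta . \tag{5.3}$$
The lemma then follows by taking $L$ to be a small negative power of $\delta$ and using the moments of $Z$.

Apply (4.2) with $s=r-1$ and $t=\tau$. Fix $y$ and condition on $\mathcal F_s$. By Lemma 4.4 and (CM), the even part of $W^\gamma$ on $[s,r]$ is
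$$W'+a(\cdot-s)\chi,$$
where $a$ is a nondegenerate Gaussian variable. The four objects $a$, $W'$, the odd part, and the force after time $r$ are independent. Changing $a$ does not change $\gamma^y$. It adds a multiple of $\int_s^r\chi(h)$ to $\mathcal A$, and the same multiple of $\int_s^r|h|^2$ to $Q$.

*Step 1: the range of $a$.* Freeze the other three objects. Survival together with $\Delta(r)<\delta$ confines $a$ to an interval of length $\delta$.

Suppose instead that $y$ survives, $\beta(r)<\delta$ and $Z(r)\le L$. Take the optimal path in (5.1) for a unit eigenvector corresponding to $\beta(r)$. It solves $\dot h=\Xi h$ on $[s,r]$, so (5.2) gives $\int_s^r|h|^2\ge c/L$. Lowering $a$ by $CL\delta$ therefore destroys the nonnegativity of $Q$. So $a$ is confined to an interval of length $CL\delta$.

*Step 2: the Jacobian.* Let $G=\partial\gamma_\tau/\partial\dot\gamma_r$, computed at fixed $\gamma_r$. The Jacobi field with data $(v,\Theta(r)v)$ at time $r$ vanishes at time $\tau$. Hence
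$$J(\tau)=G\,B(r)\,J(r).$$
On $\{Z(r)\le L\}$, (5.2) gives $\det B(r)\le CL^{d-1}\beta(r)\le CL^d$. Lemma 2.1 gives $|\det J(r)|\le L^de^{C(N'+|a|)}$, where $N'=1+\sup\|W'\|$.

*Step 3: the future.* Survival implies the event $F$ that $\gamma$ minimises the action on $[r,\tau]$ among curves on the torus with the same endpoints. Both $F$ and $G$ depend only on $(\gamma_r,\dot\gamma_r)$ and on the force after time $r$.

Fix $\gamma_r$ and this force. For a.e. endpoint $\xi$, the minimising curve is unique, because its final velocity is the gradient in $\xi$ of the minimal action. The area formula therefore gives
$$\int_{\mathbb R^d}1_F\,|\det G|\,d\dot\gamma_r\le1 .$$
The pair $(\gamma_r,\dot\gamma_r)$ is a nondegenerate Gaussian vector with fixed covariance. So $\dot\gamma_r$ has a bounded density given $\gamma_r$, and the expectation of $1_F|\det G|$ is at most $C$.

Now integrate in $a$, whose density absorbs $e^{C|a|}$, then in $W'$, and then in the remaining variables. Step 1 gives one factor $\delta$ in both cases. In the first case, $\det B(r)$ gives a second one. This proves (5.3). ∎

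For $n\ge1$, put
$$I_n=[-n,1-n],\qquad Z_n=Z(1-n),\qquad\Delta_n=\Delta(1-n),\qquad\beta_n=\min_{I_n}\beta .$$
From now on in Sections 5 and 6, $J$ solves $\dot J=\Xi J$ with $J(0)=I$, and $\Phi(r,s)=J(r)J(s)^{-1}$.

Call the block $\mathcal B_j=\{n:2^j<n\le2^{j+1}\}$ *bad* if more than half of its elements satisfy $\beta_n<2^{-9j/10}$. If it is not bad, then $\sum_{n\in\mathcal B_j}\beta_n\ge2^{j/10-1}$.

**Corollary 5.2.** *For $r\le s\le0$,*
$$|\Phi(r,s)|^2\le\frac{CZ(s)}{\beta(r)}\exp\Big(-\int_r^s\beta\Big). \tag{5.4}$$
*For $1<p<2$,*
$$\mathbb E_\tau\beta_n^{-p}\le CK^C,\qquad\mathbb P_\tau(\mathcal B_j\text{ is bad})\le CK^C2^{-9pj/10}. \tag{5.5}$$

*Proof.* Subtracting the two Riccati equations gives $\dot B=-\Xi B-B\Xi+B^2$. So if $\dot h=\Xi h$, then
$$\frac d{dr}B[h]=|Bh|^2\ge\beta\,B[h].$$
Together with (5.2), this proves (5.4).

The same equation gives $|\dot\beta|\le CZ_n\beta$ on $I_n$. Hence $\beta_n^{-p}\le CZ_n\int_{I_n}\beta^{-p}$. Hölder's inequality and Lemma 5.1, used with an exponent between $p$ and 2, give the first bound in (5.5). The second follows from Markov's inequality, applied to the number of $n\in\mathcal B_j$ with $\beta_n<2^{-9j/10}$. ∎

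## 6. One-sided estimates of order four

In this section we prove Theorem 3.3. A regular point $x$ of $\psi(0)$ with $K(x)\le K$ survives up to time $\tau$, and its Jacobian is $\det(I+\tau A)\ge2^{-d}$. By (4.2), for every $f\ge0$,
$$\mathbf E\int_{\{K(x)\le K\}}f(x)\,dx\le2^d\,\mathbb E_\tau f(\gamma_0). \tag{6.1}$$
It therefore suffices to study the point $x=\gamma_0$ under $\mathbb P_\tau$, for each integer $K$.

By Lemma 5.1, (5.5) and the Borel–Cantelli lemma, the following holds a.s. The sequences $Z_n$, $\beta_n^{-1}$ and $\Delta_n^{-1}$ are finite and grow at most polynomially, and only finitely many blocks are bad. By (5.4), $|\Phi(r,s)|$ is then bounded by a polynomial in $|r|$. For $|r|\ge4|s|$ and $|r|$ large, it is at most $\exp(-c|r|^{1/10})$. Consequently, for every $k$,
$$\int_{-\infty}^s|\Phi(r,s)|(1+|r|)^kdr\quad\text{grows at most polynomially in }|s|. \tag{6.2}$$

**Lemma 6.1.** *$\mathbb P_\tau$-a.s., $\varphi_0$ has an expansion $P_2+P_3+P_4+O(|z|^5)$.*

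*Proof.* In this proof constants may depend on $(\omega,\xi)$. We write $O_m$ for a quantity bounded by $C(1+|r|)^C|z|^m$ for $r\le0$ and $|z|\le1$. Let $\gamma+h$ be any minimiser up to time 0 with $h_0=z$.

*Step 1: $h$ and $\dot h$ are $O_1$.* Extend $h$ affinely on $[0,\tau]$, with $h_\tau=0$. By the equality case of (2.4) and Lemma 4.1,
$$\Delta_n\int_{I_n}\chi(h)\le\varphi_0(z)+\frac{|z|^2}{2\tau}\le CZ_1|z|^2 .$$
For $n\ge2$, Corollary 4.2 gives $|\dot h|\le CZ_n\operatorname{dist}(h,\mathbb Z^d)$ on $I_n$. It follows that
$$\sup_{I_n}\operatorname{dist}(h,\mathbb Z^d)^2\le CZ_n\int_{I_n}\chi(h).$$
Thus $\operatorname{dist}(h,\mathbb Z^d)$ and $\dot h$ are $O_1$ for $r\le-1$. Lipschitz dependence of the flow on its data extends this to $[-1,0]$. Integrating $\dot h$ from time 0 gives $h=O_1$.

*Step 2: iteration.* Put $w=\dot h-\Xi h$. Since $d\dot h=dM\,h+\nabla V_3(dr,h)$, we have
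$$dw=-\Xi w\,dr+\nabla V_3(dr,h).$$
By Step 1 and the decay of $\Phi$, variation of constants gives
$$w(s)=\int_{-\infty}^s\Phi(r,s)^{\mathsf T}\nabla V_3(dr,h_r),\qquad h(s)=J(s)z-\int_s^0\Phi(s,r)w(r)\,dr . \tag{6.3}$$

Suppose that $(h,\dot h)$ equals a polynomial in $z$ of degree at most $m$, plus $O_{m+1}$. Suppose also that the coefficients grow at most polynomially in $|r|$ and do not depend on the choice of the minimiser. By Step 1, this holds for $m=0$.

The function $\nabla V_3$ vanishes to second order at $0$. Expand it by Taylor's formula in (6.3), and integrate by parts on each $I_n$. By (6.2), $w$ has an expansion of the same kind of degree $m+1$, with remainder $O_{m+2}$. The second formula in (6.3) and the identity $\dot h=\Xi h+w$ then give the same for $(h,\dot h)$.

After three steps, $\dot h_0$ is a polynomial of degree 3 plus $O(|z|^4)$. For a.e. $z$ we have $\nabla\varphi_0(z)=\dot h_0$. Integrating along rays proves the lemma. ∎

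**Lemma 6.2.** *For every $m_0$, we have $\mathbb E_\tau\big[S^{m_0}\,b(\gamma_0)^{1/2}\big]\le CK^C$.*

*Proof.* Apply (2.4) on $[-n,0]$ to the path $h=J(\cdot)z$, and expand $V_2$ to third order. By (2.5), the quadratic part of $\mathcal E_{-n,0}(h)$ is
$$\tfrac12\Xi(0)[z]-\tfrac12\Xi(-n)[h_{-n}].$$
The last term and $\varphi_{-n}(h_{-n})$ are $O(Z_n|J(-n)z|^2)$, so they tend to 0. The cubic parts converge to a cubic form in $z$.

We bound the remainder by (2.3), using $|\dot h|\le CZ_n|h|$ on $I_n$. We get, for all $z$,
$$\varphi_0(z)\le\tfrac12\Xi(0)[z]+(\text{cubic form})+C|z|^4\sum_nZ_n^2\sup_{I_n}|J|^4 .$$
Comparing at $\pm z$ as $z\to0$, we see that the quadratic and cubic terms are $P_2$ and $P_3$. Since $S\le CZ_1$, (5.4) yields
$$S^{2m_0}b\le C\sum_nU_n\exp\Big(-2\sum_{k<n}\beta_k\Big),\qquad U_n=Z_1^{2m_0+2}Z_n^2\beta_n^{-2}.$$

Take $p=19/10$. By (5.5) and Hölder's inequality, $\mathbb E_\tau U_n^{p/2}\le CK^C$. This controls the terms $n=1,2$.

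Let $T_j$ be the sum of the terms with $n\in\mathcal B_{j+1}$. Distinguish whether $\mathcal B_j$ is bad or not, and use $(\sum U_n)^{p/2}\le\sum U_n^{p/2}$. Hölder's inequality gives
$$\mathbb E_\tau T_j^{1/2}\le CK^C\,2^{j/p}\Big(2^{-9(p-1)j/10}+\exp(-2^{j/10-1})\Big).$$
Since $1/p=10/19<81/100=9(p-1)/10$, these bounds are summable in $j$. ∎

*Proof of Theorem 3.3.* The expansion follows from Lemma 6.1 and (6.1), since $K(x)$ is finite at every regular point. By Lemma 6.2 and (6.1),
$$\mathbf E\int_{\{K(x)\le K\}}S^{m_0}(1+b)^{1/2}dx\le CK^C .$$
Summing over dyadic values of $K$ gives (3.1) for $m$ large. ∎

## 7. Estimates for large gradients

We restore the force and use (4.1) with $s=0$ and $t=1$. Throughout Sections 7.1–7.3, we condition on $\mathcal F_0$ and fix a point $y$ at which the expansion of Theorem 3.3 holds. The quantities $A$, $K(y)$ and $b=b(y)$ are then constants, and $W^\gamma$ is a standard Wiener process on $[0,1]$. We write $\mathcal J=\det J(1)$.

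### 7.1. The quadratic parameter

As before, write the even part of $W^\gamma$ as $W'+ar\chi$. The Gaussian variable $a$ has density $\pi_0$ and is independent of $W'$. Put $N'=1+\sup\|W'\|$.

We have $Q=Q'+a\|h\|_2^2$, where $Q'$ is determined by $W'$. This is a closed semibounded form on $L_2$ with discrete spectrum. Its lowest eigenvalue is
$$\varepsilon=a-a_*,$$
where $a_*$ depends only on $W'$. A fixed test path vanishing at both ends gives $a_*\ge-CN'$. Hence
$$|a_*|\le|a|+CN'\qquad\text{when }\varepsilon\ge0. \tag{7.1}$$

**Lemma 7.1.** *The lowest eigenvalue is a.s. simple.*

*Proof.* Perturb $W^\gamma$ by multiples of $\int_0^\cdot m(r)(e\cdot\mathbf s)^2dr$. Here $e$ is rational and $m$ runs over a countable dense subset of $C[0,1]$. The lowest eigenvalue is concave along each such line. By (CM), it is a.s. differentiable in all these directions.

Each normalised ground state $h$ provides a supporting line, with slope $2\int m(e\cdot h)^2$. So $h_r\otimes h_r$ is the same for all of them. If $h,h'$ were orthonormal ground states, then applying this to $h$, $h'$ and $(h+h')/\sqrt2$ would give $h'_r=\pm h_r$ and $h_r\cdot h'_r=0$ for all $r$. This is impossible. ∎

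Let $h_*$ be the ground state with $\|h_*\|_2=1$, its sign being chosen measurably. It is a Jacobi field for the parameter $a_*$, with $\dot h_*(0)=Ah_*(0)$ and $h_*(1)=0$. Hence $h_*(0)\ne0$, and $v_*=\dot h_*(1)\ne0$.

For $\varepsilon>0$ put $\Xi=\dot J(1)J(1)^{-1}$. We regard $\Lambda$, $-\operatorname{tr}\Xi$ and $\rho=1/\mathcal J$ as functions of $a$. By (2.5),
$$\Xi[z]=\min\{Q(h):h_1=z\},$$
where $Q$ is extended to $H^1$ by the same formula. The minimum is attained at $h^z=J(\cdot)J(1)^{-1}z$. Thus $\Lambda$ and $-\operatorname{tr}\Xi$ are convex and strictly decreasing in $a$. For each $X$ of Theorem 3.1, $X'$ denotes the left derivative in $a$.

**Lemma 7.2.** *As $\varepsilon\to0$, we have $\varepsilon\Xi\to-v_*\otimes v_*$ and $\mathcal J/\varepsilon\to\mathcal J_*\in(0,\infty)$. Moreover,*
$$\varepsilon X\to c_X,\qquad\varepsilon^2X'\to-c_X,$$
*where $c_\Lambda=c_{-\operatorname{div}u}=|v_*|^2$ and $c_\rho=1/\mathcal J_*$. For all $\varepsilon>0$,*
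$$\partial_a\log\mathcal J\ge1/\varepsilon,\qquad\varepsilon\le\mathcal J/\mathcal J_* . \tag{7.2}$$

*Proof.* Let $l$ be the path $r\mapsto rz$. Integration by parts gives
$$Q(l,h_*)=v_*\cdot z+\varepsilon\langle l,h_*\rangle .$$
Write $h^z=l+f$ with $f\in H$, and split $f$ along $h_*$ and its orthogonal complement. On the complement, $Q$ stays coercive near $\varepsilon=0$. Up to terms analytic near $\varepsilon=0$, we obtain
$$h^z=-\frac{v_*\cdot z}\varepsilon\,h_*,\qquad\Xi=-\frac{v_*\otimes v_*}\varepsilon,\qquad J(1)^{-1}=-\frac{h_*(0)\otimes v_*}{\varepsilon}.$$
The pole of $J(1)^{-1}$ has rank one, so $1/\mathcal J=O(1/\varepsilon)$. Since $\mathcal J$ is analytic in $a$ and vanishes at $a_*$, its zero there is simple. The eigenvalue $-|v_*|^2$ of $-v_*\otimes v_*$ is simple as well. Hence $\varepsilon X$ is analytic near 0 in all three cases, and the limits follow.

For (7.2), put $\Xi(t)=\dot J(t)J(t)^{-1}$. Differentiating its variational characterisation in $a$ gives
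$$\partial_a\log\mathcal J=\int_0^1\partial_a\operatorname{tr}\Xi(t)\,dt=\int_0^1\!\!\int_0^t|J(r)J(t)^{-1}|^2dr\,dt .$$
On the other hand, every $h\in H$ satisfies
$$h_r=-\int_r^1J(r)J(t)^{-1}(\dot h-\Xi h)(t)\,dt .$$
By (2.5) and the Cauchy–Schwarz inequality, $\|h\|_2^2\le Q(h)\,\partial_a\log\mathcal J$. Taking $h=h_*$ proves the first inequality. It implies that $\mathcal J/\varepsilon$ is nondecreasing, which gives the second. ∎

### 7.2. The cubic parameter

Condition on $W'$. Let $\zeta(r,z)$ be the positive multiple of $(h_*(r)\cdot\mathbf s(z))^3$ which has norm 1 in $L_2([0,1];\mathcal V)$. By (CM), the odd part of $W^\gamma$ is
$$W''+g\int_0^\cdot\zeta,$$
where $g$ has the standard normal density $\pi_1$ and is independent of $(a,W',W'')$. Put $N''=1+\sup\|W''\|$. Its exponential moments are bounded uniformly in $W'$.

The cubic term of $\mathcal A(\sigma h_*)$ has the form $c_*(g-g_*)\sigma^3$, where $g_*$ and $c_*$ depend only on $(W',W'')$. The number $c_*$ is comparable to $(\int|h_*|^6)^{1/2}\ge1$, so $c_*\ge c$. With $\eta=g-g_*$, we can write
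$$\mathcal A(h)=\mathcal A_*(h)+\varepsilon\int_0^1\chi(h)+\eta\int_0^1\zeta(r,h),$$
where $\mathcal A_*$ depends only on $(W',W'')$. The probability of survival, given everything except $g$, is
$$w(\varepsilon)=\int1_{\{\mathcal A\ge0\}}\,\pi_1(g)\,dg .$$

From now on, $R=N'+N''+|a|$, and $Y$ denotes any quantity of the form $e^{CR}(1+|A|)^C$.

**Lemma 7.3.** *If $\mathcal A\ge0$, then*
$$\eta^2\le Y\varepsilon\,(1+b+|g|). \tag{7.3}$$
*For every $m$,*
$$w(\varepsilon)\le C_m\,Y\,K(y)^{-m}\sqrt{\varepsilon(1+b)}, \tag{7.4}$$
*where the constants in $Y$ do not depend on $m$.*

*Proof.* By Lemma 2.1 and (7.1), $\|h_*\|_{[0,1]}\le Y$. The definition of $b$ and (2.3) give, for all $\sigma\in\mathbb R$,
$$0\le\mathcal A(\sigma h_*)\le\tfrac12\varepsilon\sigma^2+c_*\eta\sigma^3+Y(1+b+|g|)\sigma^4 .$$
The discriminant condition is (7.3). Note that only the upper bound on $\varphi$ was used.

Next, testing $\mathcal A\ge0$ with $h_r=(1-r)z$ gives $K(y)\le C(R+|g|)$. Split the $g$-axis into intervals $[k,k+1]$. By (7.3), the $k$-th interval contributes to $w(\varepsilon)$ at most
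$$Ce^{-ck^2}\sqrt{Y\varepsilon(2+b+|k|)}\ \Big(\frac{C(R+|k|+1)}{K(y)}\Big)^m .$$
Summing over $k$ and using $R^m\le C_me^R$ gives (7.4). ∎

**Lemma 7.4.** *A.s., $\varepsilon^{-1/2}w(\varepsilon)$ has a finite limit $w_*$ as $\varepsilon\to0$. This limit is positive with positive probability.*

*Proof. Step 1: small paths.* Write $h=\sigma h_*+f$, with $f$ orthogonal to $h_*$ in $L_2$. By Theorem 3.3 and (2.3), $\mathcal A_*$ has a Taylor expansion of order four at $0\in H$.

Its quadratic part is $\frac12Q_*(f)$, where $Q_*$ is coercive on the complement of $h_*$. Its cubic part vanishes on $h_*$. So this part equals $\sigma^2\ell(f)+O(|\sigma|\|f\|_{H^1}^2+\|f\|_{H^1}^3)$, with $\ell$ linear and continuous.

Completing the square, we find $f_*\in H$ orthogonal to $h_*$ and $\mu\in\mathbb R$ such that
$$\mathcal A(h)=\tfrac12Q_*(f-\sigma^2f_*)+\tfrac12\varepsilon\sigma^2+c_*\eta\sigma^3+\mu\sigma^4+o\big(\|f\|_{H^1}^2+\sigma^4\big) \tag{7.5}$$
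as $(\|h\|_{H^1},\varepsilon,\eta)\to0$.

*Step 2: large paths.* Suppose that $\mathcal A(h_i)\le0$, for bounded values of $(\varepsilon,\eta)$. The functions $\varphi$ and $V_2$ grow at most linearly, and $\nabla V_2$ is bounded. Hence $\mathcal A(h)\ge\frac12\|\dot h\|_2^2-C(1+\|\dot h\|_2)$, and the $h_i$ are bounded in $H^1$.

Suppose moreover that $\int\chi(h_i)^2\to0$. Any uniform limit of the $h_i$ is continuous, takes values in $\mathbb Z^d$ and vanishes at time 1. So $h_i\to0$ uniformly. By (2.3) and $\varphi(z)\ge-K(y)|z|^2/2$, we get $\|\dot h_i\|_2\le C\sup|h_i|$. Thus $h_i\to0$ in $H^1$.

*Step 3: a quartic parameter.* Define
$$\kappa_*=\inf\Big\{\kappa\in\mathbb R:\ \mathcal A_*(h)+\kappa\int\chi(h)^2\ge0\ \text{ for all }h\in H\Big\}.$$
Testing with $h=\sigma h_*+\sigma^2f_*$ gives
$$\mu+\tfrac14\kappa_*\int|h_*|^4\ge0. \tag{7.6}$$
In particular, $\kappa_*>-\infty$.

If $\kappa_*=+\infty$, there are paths with $\mathcal A_*(h_i)<-i\int\chi(h_i)^2$. By Step 2 they tend to 0 in $H^1$. But near 0, (7.5) gives $\mathcal A_*(h)\ge-C\sigma^4$, whereas $\int\chi(h)^2\ge c\|h\|_2^4\ge c\sigma^4$. This contradiction shows that $\kappa_*$ is finite.

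Write $\chi^2=c_0\chi+\chi^\perp$, with $\chi^\perp$ orthogonal to $\chi$ in $\mathcal V$, and add $\kappa r\chi^\perp$ to $W'$. Since $\nabla^2(\chi^2)(0)=0$, this adds $c_0\kappa$ to $a_*$, and leaves $h_*$, $\zeta$ and $g_*$ unchanged. So it adds $\kappa\int\chi(h)^2$ to $\mathcal A_*$, and replaces $\kappa_*$ by $\kappa_*-\kappa$.

By (CM), the law of $\kappa_*$ is equivalent to each of its translates, and hence to Lebesgue measure. Thus $\kappa_*\ne0$ a.s., and $\kappa_*<0$ with positive probability.

*Step 4: the limit.* By (7.3), survival forces $\eta=O(\sqrt\varepsilon)$ as $\varepsilon\to0$.

If $\kappa_*>0$, then $\mathcal A_*$ is negative on some path. So is $\mathcal A$ for small $(\varepsilon,\eta)$, and $w(\varepsilon)=0$ for small $\varepsilon$.

Let $\kappa_*<0$. Then $\mu>0$ by (7.6), and $\mathcal A_*\ge|\kappa_*|\int\chi^2$. Fix $\delta\in(0,1)$, and consider $\eta=O(\sqrt\varepsilon)$ with $\varepsilon$ small.

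- If $c_*|\eta|\ge(1+\delta)\sqrt{2\varepsilon\mu}$, take $h=\sigma h_*+\sigma^2f_*$ with $\sigma=-\operatorname{sgn}(\eta)\sqrt{\varepsilon/(2\mu)}$. Then (7.5) gives $\mathcal A(h)<0$.
- If $c_*|\eta|\le(1-\delta)\sqrt{2\varepsilon\mu}$, then (7.5) gives $\mathcal A\ge0$ on a fixed neighbourhood of $0\in H$. Any path with $\mathcal A(h)<0$ satisfies $|\kappa_*|\int\chi(h)^2\le C|\eta|$. By Step 2 it lies in that neighbourhood when $\varepsilon$ is small. So $\mathcal A\ge0$ on all of $H$.

Letting $\delta\to0$, we obtain
$$w_*=1_{\{\kappa_*<0\}}\ \pi_1(g_*)\,\frac{2\sqrt{2\mu}}{c_*}.\qquad∎$$

### 7.3. Upper estimates for the Jacobian

**Lemma 7.5.** *Let $\varepsilon>0$ and $X=\lambda\ge1$. If $X$ is $\Lambda$ or $-\operatorname{div}u$, then*
$$\sqrt\varepsilon\,\mathcal J/|X'|\le Y\lambda^{-7/2}.$$
*If $X=\rho$, then*
$$\sqrt\varepsilon\,\mathcal J/|X'|\le\mathcal J_*^{-3/2}\lambda^{-7/2}.$$

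*Proof.* For $X=\rho$ we have $\mathcal J=1/\lambda$. By (7.2), $|X'|\ge\lambda/\varepsilon$ and $\varepsilon\le1/(\lambda\mathcal J_*)$. This proves the second bound.

In the other two cases, $\Lambda\ge\lambda/d$. Let $e$ be a unit eigenvector of $\Xi$ for $-\Lambda$, and put $h=h^e$. Then $\dot h_1=-\Lambda e$ and $\dot h_0=Ah_0$. Lemma 2.1 gives
$$\|h\|_2\ge\Lambda/Y,\qquad|h_0|\ge\Lambda/Y .$$
Using $h$ as a test path for smaller values of $a$, we get $|X'|\ge\|h\|_2^2\ge\lambda^2/Y$. Since $J(1)h_0=e$ and $|J(1)|\le Y$, we also get $\mathcal J\le Y/\lambda$.

It remains to show that $\varepsilon\le Y/\lambda$. Let $l$ be the path $r\mapsto re$, and put $f=h-l\in H$. Since $Q(h,f)=0$,
$$Q(f)=Q(l)-Q(h)\le CR+\Lambda,\qquad\|f\|_2\ge\Lambda/Y-1 .$$
If $\Lambda\ge2Y$, the Rayleigh quotient of $f$ gives the claim. Otherwise it follows from $\varepsilon\le CR$, which is a consequence of (7.1). ∎

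For the mass density we need one more estimate, proved in the Appendix.

**Lemma 7.6.** *There are constants $C_0,C_2$ such that, for every $C_1$, the expectation over $W'$ of $e^{C_1N'-C_2|a_*|}\mathcal J_*^{-3/2}$ is at most $C(C_1)(1+|A|)^{C_0}$.*

### 7.4. Proof of the main theorems

*Proof of Theorem 3.1.* Let $\mathbf E'$ denote expectation over $(W',W'')$. In (4.2), take $f$ to be a function of $X$, and take expectations. Integrate first in $g$, on which $X$ and $\mathcal J$ do not depend. Then change variables from $a$ to $\lambda=X(a)$. This is legitimate because $X$ is locally Lipschitz, with derivative locally bounded away from zero.

We find that $X$ has the density
$$q_X(\lambda)=\mathbf E\int_{\mathbb T^d}\mathbf E'\Big[\pi_0(a)\,w(\varepsilon)\,\frac{\mathcal J}{|X'|}\Big]_{X(a)=\lambda}dy, \tag{7.7}$$
where the bracket is zero if the equation $X(a)=\lambda$ has no solution.

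As $\lambda\to\infty$, the solution satisfies $\lambda\varepsilon\to c_X$. By Lemmas 7.2 and 7.4, the bracket multiplied by $\lambda^{7/2}$ converges a.s. to $\pi_0(a_*)\,w_*\,\mathcal J_*\,c_X^{5/2}$.

We now dominate it. By (7.4) and Lemma 7.5, for $\lambda\ge1$ it is at most
$$C_m\,\pi_0(a)\,e^{C(N'+N''+|a|)}(1+|A|)^C\,K(y)^{-m}(1+b)^{1/2},$$
with an additional factor $\mathcal J_*^{-3/2}$ when $X=\rho$. By (7.1) and the Gaussian decay of $\pi_0$,
$$\pi_0(a)e^{C|a|}\le Ce^{C_1N'-C_2|a_*|}$$
for a suitable $C_1$. This gives a majorant which does not depend on $\lambda$.

Apply $\mathbf E'$, using Lemma 7.6 when $X=\rho$. Since $|A|\le C(S+K(y))$, the result is at most
$$C_m\,S^{m_0}K(y)^{m_0-m}(1+b(y))^{1/2},$$
where $m_0$ does not depend on $m$. For $m$ large this is integrable in $(\omega,y)$, by (3.1). Dominated convergence yields
$$C_X=\mathbf E\int_{\mathbb T^d}\mathbf E'\big[\pi_0(a_*)\,w_*\,\mathcal J_*\,c_X^{5/2}\big]\,dy<\infty . \tag{7.8}$$
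By Lemma 7.4, $C_X>0$. Finally, $c_\Lambda=c_{-\operatorname{div}u}$, so the two corresponding constants coincide. ∎

*Proof of Theorem 3.2.* Take $X=\Lambda$, and insert a bounded continuous function of $\Xi/\Lambda$ in (7.7). By Lemma 7.2, $\Xi/\Lambda\to-e\otimes e$ with $e=v_*/|v_*|$. The same dominated convergence, followed by integration over $(\lambda,\infty)$, proves the first assertion. The law of $e$ is obtained by weighting with the integrand of (7.8).

By Lemma 4.1, $|\Xi|\le\sqrt d\,\max(\Lambda,CN_1^2)$, and $N_1$ has moments of all orders. For every $\delta>0$, the first assertion therefore gives
$$\mathbb P(\Lambda>\lambda)\le\mathbb P(|\Xi|>\lambda)\le\mathbb P\big(\Lambda>\lambda/(1+\delta)\big)+o(\lambda^{-5/2}).$$
Together with Theorem 3.1, this proves the tail asymptotics, and hence the statement on moments. ∎

## Appendix: proof of Lemma 7.6

For $L\ge1$, let $Y$ denote any quantity of the form $e^{CL}(1+|A|)^C$. We first show that
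$$\mathbf E'\big[\mathcal J_*^{-7/4};\ N'\le L,\ |a_*|\le L\big]\le Y . \tag{A.1}$$

*Step 1: reduction to a matrix.* Consider the event
$$E=\{N'\le L,\ |a|\le L+1,\ 0<\varepsilon<1\}.$$
On $E$, let $U$ be the matrix Jacobi field with $U(0)=I$ and $U(1)=0$, and put $\Theta=\dot UU^{-1}$. Constant and affine test paths in (2.5) give
$$-CL\le\Theta(r)\le\Xi(r)\le|A|+CL,\qquad0\le r\le\tfrac12 .$$

Let $B=A-\Theta(0)$, with eigenvalues $0<\beta_1\le\dots\le\beta_d\le Y$. As in (5.1),
$$B[z]=\min\{Q(h):h\in H,\ h_0=z\}.$$
Lemma 2.1 gives $|h_*(0)|\ge1/Y$, and also $\|Uz\|_2\ge|z|/Y$. Testing with $h_*$ and with $Uz$, we obtain
$$\varepsilon/Y\le\beta_1\le Y\varepsilon .$$
The Wronskian $U^{\mathsf T}\dot J-\dot U^{\mathsf T}J$ is constant, so $B=-\dot U(1)^{\mathsf T}J(1)$. Since $|\dot U(1)|\le Y$, we get $\det B\le Y\mathcal J$. Therefore
$$\mathcal J/\varepsilon\ge Y^{-1}\beta_2\cdots\beta_d\qquad\text{on }E. \tag{A.2}$$

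*Step 2: a density bound.* For an integer $k$ with $|k|\le L+1$, let $\mathbf E_k$ denote expectation when $a$ has the shifted density $\pi_0(\cdot-k)$. Then $M$ is a Wiener process in the symmetric matrices, with drift $kI$. It is nondegenerate, because the matrices $n\otimes n$, $n\in\mathcal N$, span that space.

Run the Riccati equation for $\Theta$ backwards from time $1/2$. On $E$, it agrees with an equation which has additive noise and a truncated drift bounded by $R_0=C(L+|A|)^2$.

We use the following consequence of Aronson's upper bound [Aro], applied on a time interval of length $R_0^{-2}$. A diffusion in $\mathbb R^\nu$ with fixed nondegenerate constant covariance and drift bounded by $R_0\ge2$ has, at time $1/2$, a density at most $CR_0^\nu$. Hence the law of $B$, restricted to $E$, has a density at most $Y$.

*Step 3: integration.* In terms of eigenvalues, Lebesgue measure on symmetric matrices has the weight $\prod_{i<j}(\beta_j-\beta_i)$. Here this weight is at most $Y\beta_2\cdots\beta_d$. By (A.2), for $0<\delta<1$,
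$$\mathbf E_k\big[(\mathcal J/\varepsilon)^{-7/4};\ E,\ \varepsilon<\delta\big]\le Y\int_0^{Y\delta}d\beta_1\prod_{j=2}^d\int_0^Y\beta_j^{-3/4}d\beta_j\le Y\delta .$$
The sum over $k$ of the densities $\pi_0(\cdot-k)$ is bounded below on $[-L-1,L+1]$. Sum over $k$, divide by $\delta$, and let $\delta\to0$. Fatou's lemma gives (A.1).

*Step 4: conclusion.* For integers $L\ge2$, consider the event $\{L-1\le\max(N',|a_*|)<L\}$. On it,
$$e^{-C_2|a_*|}\le e^{C_2(N'-L+1)}.$$
Apply Hölder's inequality with exponents $7/6$ and $7$, together with (A.1) and the Gaussian tails of $N'$. This event then contributes at most
$$C(C_1,C_2)\,e^{(C-C_2)L}(1+|A|)^{C_0},$$
where $C$ and $C_0$ come from (A.1). Taking $C_2>C$ and summing over $L$ proves the lemma. ∎
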